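\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Essential spectrum of critical indefinite Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a smooth closed hypersurface $\Sigma$ divide a bounded domain of $\RR^n$, $n\ge3$, into two parts $\Omega_\pm$, and let $\cL$ be the self-adjoint Dirichlet realization of $-\nabla\cdot(1_{\Omega_-}-1_{\Omega_+})\nabla$. We determine the essential spectrum of $\cL$ for every $\Sigma$, in terms of a Hamiltonian flow on $T^*\Sigma$ built from the second fundamental form. It is the whole real line unless the non-stationary orbits of zero energy are all closed and have bounded periods. In the remaining case it is given by Bohr--Sommerfeld conditions and by quadratic model operators. We deduce that $\cL$ has compact resolvent if and only if each component of $\Sigma$ is strictly $(n-2)$-convex, that the essential spectrum is otherwise unbounded, and that for a generic interface it is either empty or equal to $\RR$. There are surfaces of revolution for which it is an arithmetic progression.
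\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge3$ and two non-empty bounded open sets $\Omega_-\Subset\Omega\subset\RR^n$ with $C^\infty$ boundaries. Put $\Omega_+:=\Omega\setminus\overline{\Omega_-}$, call $\Sigma:=\partial\Omega_-$ the \emph{interface}, and let $N_\pm$ be the unit normal on $\Sigma$ pointing out of $\Omega_\pm$. The expression $-\nabla\cdot(1_{\Omega_-}-\mu1_{\Omega_+})\nabla$ with $\mu>0$ models the contact of a dielectric with a negative-index material. We are concerned with the \emph{critical contrast} $\mu=1$, that is, with the operator
\[
L(u_-,u_+)=(-\Delta u_-,\Delta u_+)
\]
in $L^2(\Omega)$, defined on the pairs $(u_-,u_+)\in H^2(\Omega_-)\oplus H^2(\Omega_+)$ such that
\[
u_-=u_+\ \text{ and }\ N_-\cdot\nabla u_-=N_+\cdot\nabla u_+\ \text{ on }\Sigma,\qquad u_+=0\ \text{ on }\partial\Omega.
\]
Cacciapuoti, Pankrashkin and Posilicano \cite{CPP} proved that $L$ is essentially self-adjoint. Our purpose is to compute the essential spectrum of its closure $\cL$, with no geometric assumption on $\Sigma$.

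For $\mu\ne1$ the corresponding operator has compact resolvent \cite{BDR,CPP}. Behrndt and Krej\v ci\v r\'ik \cite{BK} found that the critical contrast produces essential spectrum on a rectangle; see \cite{Fa,P19} for further examples and a survey. For smooth closed interfaces in the plane the essential spectrum is always $\{0\}$ by \cite[Theorem~2]{CPP}. For $n\ge3$, two situations are treated in \cite[Theorem~3]{CPP}. The resolvent is compact if the components of $\Sigma$ are strictly convex, a condition related to the well-posedness results of \cite{Ng,Ola}, and $0\in\sigma_\ess(\cL)$ if $\Sigma$ has a flat part. Very recently Pankrashkin \cite{P26} showed for $n=3$ that a band of a circular cylinder in $\Sigma$ produces a half-line of essential spectrum, so that two bands with opposite orientations give all of $\RR$. To our knowledge, no necessary and sufficient condition for a compact resolvent was known, and no formula for $\sigma_\ess(\cL)$ covering general interfaces.

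Let $W=\mathrm{d}N_-$ be the Weingarten map, with eigenvalues $k_1,\dots,k_{n-1}$. We identify vectors and covectors by the metric of $\Sigma$ and consider on $T^*\Sigma\setminus0$ the function
\begin{equation}\label{eq-p}
p(x,\xi):=\frac{\langle W_x\xi,\xi\rangle-(\tr W_x)|\xi|^2}{|\xi|}.
\end{equation}
It is homogeneous of degree one, so its Hamiltonian vector field $H_p$ has a complete flow $\Phi_t$. Set
\[
Z:=\{p=0\},\qquad Z_0:=\{\mathrm{d}p=0\}\subseteq Z,\qquad Z_1:=Z\setminus Z_0.
\]
For $\rho\in Z_1$ let $T(\rho)\in(0,\infty]$ be the least $t>0$ with $\Phi_t\rho=\rho$, and let
\[
T_*:=\sup_{\rho\in Z_1}T(\rho),\qquad T_*:=0\ \text{ if }Z_1=\emptyset.
\]
If $n=3$, the orbits in $Z_1$ project to the asymptotic lines in the region of negative Gauss curvature. We attach subsets of $\RR$ to two kinds of orbits.

A closed orbit $\gamma\subset Z_1$ through $\rho$, with least period $T$, will be called \emph{neutral} if $\mathrm{d}\Phi_T(\rho)$ induces the identity on $T_\rho Z_1/\RR H_p(\rho)$. Any Lagrangian plane $\Pi\subset T_\rho Z_1$ then gives a loop $\mathrm{d}\Phi_t(\rho)\Pi$, $0\le t\le T$. Its Maslov index $\nu(\gamma)$ with respect to the fibres of $T^*\Sigma$ is even and independent of $\Pi$ (see Lemma~\ref{lem-packets}). We put
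\[
\sigma_\gamma:=\frac{2\pi}{T}\Big(\ZZ+\frac{\nu(\gamma)}4\Big).
\]

For $\rho\in Z_0$ let $q_\rho:=\frac12\mathrm{d}^2p(\rho)$, written in canonical coordinates, and let $q_\rho^w$ be its Weyl quantization in $L^2(\RR^{n-1})$. The spectrum of $q^w_\rho$ does not depend on the coordinates. Let $J_\rho$ be the union of $\{0\}$ and of those of the two half-lines $\pm(0,\infty)$ for which there exist $\rho_j\to\rho$ with $\pm p(\rho_j)>0$ and $|\mathrm{d}p(\rho_j)|^2/p(\rho_j)\to0$. We put
\[
\sigma_\rho:=\sigma(q_\rho^w)+J_\rho.
\]

\begin{theorem}[Essential spectrum]\label{thm1}
Let $n\ge3$.
\begin{itemize}
\item[(a)] If $T_*=\infty$, in particular if some orbit in $Z_1$ is not closed, then $\sigma_\ess(\cL)=\RR$.
\item[(b)] If $T_*<\infty$, then the neutral orbits are dense in $Z_1$ and
\[
\sigma_\ess(\cL)=\overline{\bigcup_{\gamma\text{ neutral}}\sigma_\gamma\ \cup\ \bigcup_{\rho\in Z_0}\sigma_\rho}\,.
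\]
\end{itemize}
\end{theorem}

As a first consequence we find the exact condition for the spectrum to be discrete.

\begin{theorem}[Compact resolvent]\label{thm2}
For $n\ge3$ the following are equivalent:
\begin{itemize}
\item[(a)] $\cL$ has compact resolvent;
\item[(b)] $\dom\cL\subseteq H^s(\Omega_-)\oplus H^s(\Omega_+)$ for some $s>0$;
\item[(c)] $\dom\cL\subseteq H^1_0(\Omega)$;
\item[(d)] each connected component of $\Sigma$ is strictly $(n-2)$-convex, that is, the sums $\sum_{i\ne j}k_i$, $j=1,\dots,n-1$, are all positive on it or all negative on it.
\end{itemize}
If they fail, then $\sigma_\ess(\cL)$ is unbounded. If an open part of $\Sigma$ lies in a hyperplane, then $\sigma_\ess(\cL)$ contains a half-line.
\end{theorem}

Thus the convexity condition of \cite{CPP} is necessary for $n=3$ and can be weakened for $n\ge4$. Moreover, the two-dimensional answer $\sigma_\ess(\cL)=\{0\}$ never occurs for $n\ge3$.

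Next we show that the behaviour exhibited in \cite{P26} is the typical one when (d) fails. Let $\mathcal{E}$ be the set of embeddings $\Sigma\to\Omega$ isotopic to the inclusion. It is a Baire space in the $C^\infty$ topology, and each of its elements defines an operator $\cL$.

\begin{theorem}[Generic interfaces]\label{thm3}
Let $n\ge3$. For a residual set of embeddings in $\mathcal{E}$, the essential spectrum of $\cL$ is either empty or equal to $\RR$.
\end{theorem}

Section~\ref{sec2} collects the facts on closed orbits and wave packets that we need. In Section~\ref{sec3} we use the resolvent formula of \cite{CPP} to pass to a first order pseudodifferential operator on $\Sigma$. Its principal symbol \eqref{eq-p} appears in \cite{CPP} up to a constant factor; we also need its subprincipal symbol, which turns out to vanish. The three theorems are proved in Section~\ref{sec4}. For Dirac operators with critical shell interactions \cite{BBHP,BP} a similar reduction leads to an operator of order zero, whose essential spectrum can be read from the values of the symbol. In our case the operator is non-elliptic and of order one, and this is why the dynamics enters.

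Several ideas in the proof are classical. The spectral contrast between periodic and non-periodic flows goes back to Duistermaat and Guillemin \cite{DG} and Helton \cite{He}. Quadratic models at double characteristics are due to Melin, H\"ormander and others, see \cite[Chapter~XXII]{Ho}. We use the wave packet transform of C\'ordoba and Fefferman \cite{CF} and the propagation of coherent states as in \cite{CR}. The computation in Lemma~\ref{lem-orbit} follows Paul and Uribe \cite{PU}, and Lemma~\ref{lem-limit} is a phase space version of the method of limit operators, cf.\ \cite{LS}.

Both parts of the formula in Theorem~\ref{thm1}(b) are needed, already for surfaces of revolution. The following examples are worked out in Section~\ref{sec5}.

\begin{proposition}\label{prop4}
Let $n=3$.
\begin{itemize}
\item[(a)] If $\Omega_-=\{x_1^2+x_2^2+x_3^4<1\}$, then $\sigma_\ess(\cL)=\{-\sqrt6\,(2j+1):j=0,1,2,\dots\}$.
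\item[(b)] Let $\Omega_-=\{x_1^2+x_2^2<r(x_3)^2,\ |x_3|<1\}$ be a smooth body with positive Gauss curvature at its two poles and $r>0$ on $(-1,1)$. Assume that $r''$ has exactly two zeros $z_-<z_+$, both simple. Put $w:=\sqrt{1+r'^2}$ and
\[
\alpha:=2\int_{z_-}^{z_+}\sqrt{\frac{r''}{r}}\,\mathrm{d}z,\qquad
\tau:=\int_{z_-}^{z_+}w^2\sqrt{\frac{r(w^2+rr'')}{r''}}\,\mathrm{d}z.
\]
If $\alpha/2\pi$ is irrational, then $\sigma_\ess(\cL)=\RR$. If it is rational with lowest denominator $l$, then $\sigma_\ess(\cL)=\frac{\pi}{l\tau}(l+2\ZZ)$. Both cases occur.
\item[(c)] If $\Sigma$ is a standard torus of revolution, then $\sigma_\ess(\cL)=\RR$.
\end{itemize}
\end{proposition}

In particular, a non-empty essential spectrum need not contain $0$.

\section{Preliminaries}\label{sec2}

Throughout, $d:=n-1$, $\cS$ is the Schwartz space on $\RR^d$, and scalar products are anti-linear in the first argument. We write $\Psi^k$ for the classical pseudodifferential operators of order at most $k$ on $\Sigma$.

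\subsection{Quadratic Hamiltonians}\label{sec21}
We recall some facts from \cite[Chapter~4]{Fo} and \cite[Chapter~XXI]{Ho}. Points of $\RR^{2d}$ are denoted by $X=(Y,\Xi)$, and $b^w=b^w(Y,-i\partial_Y)$ is the Weyl quantization of $b$. If $q$ is a real quadratic form, then $q^w$ is essentially self-adjoint on $\cS$, the map $(q,f)\mapsto e^{-iq^w}f\in\cS$ is continuous, and
\begin{equation}\label{eq-egorov}
e^{itq^w}b^we^{-itq^w}=(b\circ\exp tH_q)^w.
\end{equation}
The operators $e^{-iq^w}$ generate the metaplectic group, a connected double cover of the symplectic group $\mathrm{Sp}$. A loop of class $m\in\pi_1(\mathrm{Sp})=\ZZ$ lifts to a path from $1$ to $(-1)^m$, and it moves any Lagrangian plane along a loop of Maslov index $2m$.

If $\ell,\ell'$ are real linear forms with $\{\ell,\ell'\}=0$, then $H_{\ell\ell'}^2=0$ and $(\ell\ell')^w=\ell^w\ell'^w$. Integrating the derivative of $e^{-is(\ell\ell')^w}f$ in $s$, we get
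\begin{equation}\label{eq-shear}
e^{-i(\ell\ell')^w}f-f\in\ell^w\cS,\qquad f\in\cS.
\end{equation}
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem-quad}
Let $q$ be a real quadratic form and $\lambda\in\RR$. If $(q^w-\lambda)v=0$ for some non-zero $v\in\cS'$, then $\lambda\in\sigma(q^w)$.
\end{lemma}

\subsection{Closed orbits}

\begin{lemma}\label{lem-periods}
\textup{(a)} One has $\inf_{Z_1}T>0$, with a bound that is uniform under $C^2$-small changes of $p$.

\textup{(b)} If $T_*<\infty$, then the neutral orbits are dense in $Z_1$.

\textup{(c)} Let $\rho$ lie on a neutral orbit and let $\ell$ be a non-zero multiple of $\mathrm{d}p(\rho)$. Then $\mathrm{d}\Phi_{T(\rho)}(\rho)=1+H_{\ell\ell'}$ for a linear form $\ell'$ with $\{\ell,\ell'\}=0$.
\end{lemma}

\begin{proof}
(a) By homogeneity we may take $\rho$ in the unit cosphere bundle. In a chart, Gronwall's inequality gives $|H_p(\Phi_t\rho)-H_p(\rho)|\le(e^{Ct}-1)|H_p(\rho)|$ for small $t>0$. The orbit cannot close as long as $e^{Ct}<2$.

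(b) By (a), the finite function $T$ is lower semicontinuous on $Z_1$, so its points of continuity are dense by Baire's theorem. Let $\rho$ be such a point, and take a small transversal to the flow in $Z_1$ through $\rho$. For $\rho'$ on the transversal close to $\rho$, there is only one return time close to $T(\rho)$, and it must be $T(\rho')$. Hence the Poincar\'e map is the identity near $\rho$.

(c) The symplectic matrix $M=\mathrm{d}\Phi_{T(\rho)}(\rho)$ fixes $H_\ell$. For $X\in\ker\ell$ one has $MX=X+\ell''(X)H_\ell$, where $\ell''$ is a linear form with $\ell''(H_\ell)=0$, which we extend to $\RR^{2d}$. Then $(1-H_{\ell\ell''})M$ is symplectic and equal to the identity on $\ker\ell$, so it is a transvection $1+cH_{\ell^2}$. Take $\ell'=\ell''+c\ell$.
\end{proof}

\subsection{Wave packets}\label{sec23}
We identify functions on $\Sigma$ with half-densities, so that the $L^2$ norm is the Euclidean one in any chart. In this subsection $P\in\Psi^1$ is a symmetric operator with principal symbol $p$ and vanishing subprincipal symbol. Such an operator is essentially self-adjoint on $C^\infty(\Sigma)$, see \cite[Section~4]{CPP}. We keep the notation $P$ for the closure and put $U(t):=e^{-itP}$.

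Orient $\Sigma$ and fix finitely many positively oriented charts. In each of them choose a real cut-off $\chi$ equal to $1$ on an open set $V$, in such a way that the sets $V$ cover $\Sigma$. For $\rho=(x,\xi)$ and $0<h\le1$ define
\[
K_{\rho,h}f(y):=h^{-d/4}e^{i\xi\cdot(y-x)/h}f\Big(\frac{y-x}{\sqrt h}\Big),\qquad I_{\rho,h}:=\chi K_{\rho,h}:L^2(\RR^d)\to L^2(\Sigma).
\]
The operator $K_{\rho,h}$ is unitary in $L^2(\RR^d)$. We extend the notation $q_\rho=\frac12\mathrm{d}^2p(\rho)$ to all points $\rho$ of the chart and set
\[
b_{\rho,h}(X):=h^{-1}p(\rho)+h^{-1/2}\,\mathrm{d}p(\rho)X+q_\rho(X).
\]
Below, $O(h^N)$ refers to the norm of $L^2(\Sigma)$, and $O_\cS(\sqrt h)$ stands for $\sqrt h$ times a bounded family in $\cS$, which may depend on $N$.

\begin{lemma}\label{lem-packets}
For every $N$ the following holds, uniformly for $\rho$ in compact subsets of $T^*V\setminus0$, $f$ in bounded subsets of $\cS$ and bounded $t$.
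\begin{itemize}
\item[(a)] $PI_{\rho,h}f=I_{\rho,h}\big(b_{\rho,h}^wf+O_\cS(\sqrt h)\big)+O(h^N)$.
\item[(b)] If $\Phi_t\rho$ lies over a compact subset of the set $V'$ of any of the charts, and $I'$ refers to that chart, then
\[
U(t)I_{\rho,h}f=I'_{\Phi_t\rho,h}\big(\cM_tf+O_\cS(\sqrt h)\big)+O(h^N),
\]
where $\cM_t$ is a metaplectic operator lying over $\mathrm{d}\Phi_t(\rho)$.
\item[(c)] If $\rho$ lies on a neutral orbit $\gamma$, $T=T(\rho)$ and $I'=I$, then $\nu(\gamma)$ is even and $\cM_T=(-1)^{\nu(\gamma)/2}e^{-i(\ell\ell')^w}$, with $\ell,\ell'$ as in Lemma~\ref{lem-periods}\textup{(c)}.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In the chart, the Weyl symbol of $P$ is $p$ plus a symbol of order $-1$. Cutting it off to a small neighbourhood of $\rho$ in the variables $(y,h\eta)$ changes $PI_{\rho,h}f$ by $O(h^\infty)$, and so does the removal of $\chi$. Conjugation by $K_{\rho,h}$ substitutes $(y,h\eta)=\rho+\sqrt hX$ in the symbol, which becomes $h^{-1}p(\rho+\sqrt hX)$ plus terms of order $h$. Taylor expansion to high order, as in \cite[Chapter~4]{CR}, gives
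\[
PI_{\rho,h}f=I_{\rho,h}(b_{\rho,h}+\sqrt h\,r_{\rho,h})^wf+O(h^N).
\]
Here $r_{\rho,h}$ is a polynomial with bounded coefficients, smooth in $\rho$, whose degree depends only on $N$.

(b) Suppose first that $\rho_t=\Phi_t\rho=(x_t,\xi_t)$ stays in one chart. Hamilton's equations and Euler's identity $\xi_t\cdot\dot x_t=p(\rho_t)$ give
\[
i\partial_t(K_{\rho_t,h}f)=K_{\rho_t,h}\big(h^{-1}p(\rho_t)+h^{-1/2}\mathrm{d}p(\rho_t)X\big)^wf.
\]
Therefore
\[
(i\partial_t-P)I_{\rho_t,h}f_t=I_{\rho_t,h}\big(i\partial_t-q^w_{\rho_t}-\sqrt h\,r^w_{\rho_t,h}\big)f_t+O(h^N).
\]
The propagator $\cM_t$ of $q_{\rho_t}^w$ is the continuous lift of the path $\mathrm{d}\Phi_t(\rho)$. Take for $f_t$ the Dyson series in $\sqrt h\,r^w_{\rho_t,h}$ that starts with $\cM_tf$, truncated after $2N$ terms. Duhamel's formula then gives the claim.

Now let $y=\psi(y')$ be a change of charts with $x=\psi(x')$. Taylor expansion of $\psi(x'+\sqrt hY)$ shows that $I_{\rho,h}f=I'_{\rho,h}(\mathcal{C}f+O_\cS(\sqrt h))+O(h^N)$, where
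\[
\mathcal{C}f(Y)=(\det C)^{1/2}e^{iQ(Y)}f(CY),\qquad C=\psi'(x'),\quad Q(Y)=\tfrac12\xi\cdot\psi''(x')(Y,Y).
\]
The operators of this form, with $\det C>0$ and $Q$ any real quadratic form, make up a connected subgroup $\mathcal{G}$ of the metaplectic group. Its elements lie over matrices preserving the plane $\{Y=0\}$, and $\mathcal{C}$ lies over the differential of the induced change of coordinates in $T^*\Sigma$. The general case follows by cutting the orbit into a bounded number of pieces.

(c) Join each transition operator $\mathcal{C}$ to $1$ within $\mathcal{G}$. The construction in (b) then yields a path from $1$ to $\cM_T$, which we continue by $e^{is(\ell\ell')^w}\cM_T$, $0\le s\le1$. By Lemma~\ref{lem-periods}(c) the whole path projects to a loop in $\mathrm{Sp}$, of class $m$ say. Hence $\cM_T=(-1)^me^{-i(\ell\ell')^w}$. Apply this loop to a Lagrangian plane $\Pi\subset\ker\ell$. As $H_\ell\in\Pi$, the plane does not move during the last piece. The pieces in $\mathcal{G}$ only change the trivialization and keep the vertical plane fixed. So the resulting loop of planes has Maslov index $\nu(\gamma)$, and $\nu(\gamma)=2m$.
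\end{proof}

\section{Reduction to the interface}\label{sec3}

Let $A:=(-\Delta^D_-)\oplus\Delta^D_+$, where $\Delta^D_\pm$ are the Dirichlet Laplacians in $\Omega_\pm$. This operator has compact resolvent. For $z$ non-real or zero, let $\mathcal{P}^\pm_z\varphi$ be the solution of $-\Delta u=zu$ in $\Omega_\pm$ with $u=\varphi$ on $\Sigma$ and, in the case of $\Omega_+$, with $u=0$ on $\partial\Omega$. Let $D_z^\pm\varphi:=N_\pm\cdot\nabla\mathcal{P}^\pm_z\varphi$ on $\Sigma$ and $\Lambda:=(1-\Delta_\Sigma)^{1/2}$, and put
\begin{gather*}
P:=\Lambda^{\frac12}(D_0^--D_0^+)\Lambda^{\frac12},\qquad M_z:=P-\Lambda^{\frac12}(D_z^--D^+_{-z})\Lambda^{\frac12},\\
G_z\varphi:=\big(\mathcal{P}^-_z\Lambda^{\frac12}\varphi,\ \mathcal{P}^+_{-z}\Lambda^{\frac12}\varphi\big).
\end{gather*}
We quote the following from \cite[Sections~2--4]{CPP}, where $P/2$ is called $\Psi_1$. The operator $P$ is symmetric and belongs to $\Psi^1$; again we identify it with its self-adjoint closure. For non-real $z$ the operators $G_z:L^2(\Sigma)\to L^2(\Omega)$, $M_z$ and $(P-M_z)^{-1}$ are bounded, and
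\begin{align}
(\cL-z)^{-1}&=(A-z)^{-1}+G_z(P-M_z)^{-1}G_{\bar z}^*,\label{eq-krein}\\
G_z-G_{\bar z}&=(z-\bar z)(A-z)^{-1}G_{\bar z}.\label{eq-gamma}
\end{align}
Green's formula gives in addition
\begin{equation}\label{eq-green}
M_z-M_{\bar z}=(z-\bar z)G_z^*G_z.
\end{equation}

\begin{lemma}\label{lem-symbol}
The operator $P$ has principal symbol \eqref{eq-p} and vanishing subprincipal symbol. Moreover, $M_z-z\in\Psi^{-1}$.
\end{lemma}

\begin{proof}
Use the coordinates $x+tN_-(x)$ near $\Sigma$. Let $\Delta_t$ and $|\xi|_t=|(1+tW)^{-1}\xi|$ be the Laplace--Beltrami operator and the norm of covectors on the parallel hypersurface, and put $\Lambda_t:=(1-\Delta_t)^{1/2}$. Then $\Delta=\partial_t^2+m_t\partial_t+\Delta_t$ with $m_t=\partial_t\log\det(1+tW)$. By the standard factorization of $\Delta+z$, see \cite[Section~1]{LU}, there are smooth families $E_\pm(t)\in\Psi^1$ with principal symbol $|\xi|_t$ such that, modulo smoothing operators,
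\begin{equation}\label{eq-ricc}
\mp\partial_tE_\pm+E_\pm^2\mp m_tE_\pm+\Delta_t+z\equiv0,\qquad E_\pm(0)\equiv D_z^\pm.
\end{equation}
Subtracting the same equation for $z=0$, we see that $D_z^\pm-D_0^\pm$ has order $-1$ and principal symbol $-z/(2|\xi|)$. This proves the claim about $M_z$.

Now let $z=0$, $E:=E_-+E_+$ and $B:=E_--E_+\in\Psi^0$. The sum of the two equations \eqref{eq-ricc} shows that $E^2-4\Lambda_t^2\in\Psi^0$, hence $E-2\Lambda_t\in\Psi^{-1}$. Their difference reads $\partial_tE+\frac12(EB+BE)+m_tE\equiv0$. At $t=0$ we have
\[
\Lambda B+B\Lambda-2\Lambda^{\frac12}B\Lambda^{\frac12}=\big[\Lambda^{\frac12},[\Lambda^{\frac12},B]\big]\in\Psi^{-1},
\]
and therefore $P=-\partial_t\Lambda_t|_{t=0}-m_0\Lambda$ modulo $\Psi^{-1}$. Put $j_t:=\det(1+tW)^{1/2}$. The operator $\widetilde\Lambda_t:=j_t\Lambda_tj_t^{-1}$ is $\Lambda_t$ acting on half-densities, so it has principal symbol $|\xi|_t$ and vanishing subprincipal symbol. Since $\partial_t\widetilde\Lambda_t=\partial_t\Lambda_t+\frac12[m_0,\Lambda]$ at $t=0$, we obtain
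\[
P=-\partial_t\widetilde\Lambda_t\big|_{t=0}-\tfrac12(m_0\Lambda+\Lambda m_0)\quad\text{modulo }\Psi^{-1}.
\]
Both terms have vanishing subprincipal symbol. Their principal symbols are $\langle W\xi,\xi\rangle/|\xi|$ and $-(\tr W)|\xi|$.
\end{proof}

\begin{proposition}\label{prop-red}
One has $\sigma_\ess(\cL)=\sigma_\ess(P)$.
\end{proposition}

\begin{proof}
Fix a non-real $z$. By Lemma~\ref{lem-symbol}, \eqref{eq-gamma} and \eqref{eq-green}, the operators
\[
(P-M_z)^{-1}-(P-z)^{-1},\qquad G_z-G_{\bar z},\qquad G_z^*G_z-1
\]
are compact. By \eqref{eq-krein}, $(\cL-z)^{-1}$ is thus a compact perturbation of $G_z(P-z)^{-1}G_z^*$. Away from $0$, the latter has the same essential spectrum as $(P-z)^{-1}G_z^*G_z$, which is a compact perturbation of $(P-z)^{-1}$. The spectral mapping theorem gives the result.
\end{proof}

\section{Proofs of main results}\label{sec4}

By Proposition~\ref{prop-red} we may work with $P$, to which Lemma~\ref{lem-packets} applies. We first construct quasimodes, using Weyl's criterion in the following form: if $w_j\in\dom P$ converge weakly to $0$ and $\|w_j\|$ has a positive limit, then
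\begin{equation}\label{eq-weyl}
\dist\big(\lambda,\sigma_\ess(P)\big)\le\liminf_j\frac{\|(P-\lambda)w_j\|}{\|w_j\|},\qquad\lambda\in\RR.
\end{equation}
We write $\phi(Y):=\pi^{-d/4}e^{-|Y|^2/2}$.

\begin{lemma}\label{lem-crit}
If $\rho\in Z_0$, then $\sigma_\rho\subseteq\sigma_\ess(P)$.
\end{lemma}

\begin{proof}
Let $c\in J_\rho$. There are $\rho_j\to\rho$ and $h_j\to0$ with $b_{\rho_j,h_j}\to c+q_\rho$. Indeed, take $\rho_j=\rho$ if $c=0$, and otherwise take $\rho_j$ from the definition of $J_\rho$ and $h_j=p(\rho_j)/c$. For $f\in\cS$, the functions $w_j=I_{\rho_j,h_j}f$ tend weakly to $0$ and $\|w_j\|\to\|f\|$. By Lemma~\ref{lem-packets}(a), $\|(P-\lambda)w_j\|\to\|(q_\rho^w+c-\lambda)f\|$. As $\cS$ is a core for $q^w_\rho$, \eqref{eq-weyl} yields $c+\sigma(q^w_\rho)\subseteq\sigma_\ess(P)$.
\end{proof}

\begin{lemma}\label{lem-orbit}
If $\rho\in Z_1$, then $\dist(\lambda,\sigma_\ess(P))\le\pi/T(\rho)$ for all $\lambda\in\RR$. If the orbit $\gamma$ of $\rho$ is closed and neutral, then $\sigma_\gamma\subseteq\sigma_\ess(P)$.
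\end{lemma}

\begin{proof}
Put $\ell:=\mathrm{d}p(\rho)$, $\phi_h:=I_{\rho,h}\phi$ and $\kappa_h(t):=\langle\phi_h,U(t)\phi_h\rangle$. By Lemma~\ref{lem-packets}(b), for bounded $t$,
\[
|\kappa_h(t)|\le C\big(1+h^{-1/2}\dist(\Phi_t\rho,\rho)\big)^{-2}+Ch.
\]
Let $\mathcal{T}$ be the discrete set of all $t_0\in\RR$ with $\Phi_{t_0}\rho=\rho$. Near $t_0\in\mathcal{T}$ one has $\dist(\Phi_t\rho,\rho)\ge c|t-t_0|$, because $H_p(\rho)\ne0$. Since $p(\rho)=0$, Lemma~\ref{lem-packets}(a) and Duhamel's formula give $U(-\sqrt hs)\phi_h=I_{\rho,h}e^{is\ell^w}\phi+O(\sqrt h)$ for fixed $s$. Hence $\kappa_h(t_0+\sqrt hs)\to\langle e^{is\ell^w}\phi,\cM_{t_0}\phi\rangle$. By dominated convergence, for $\psi\in C_c^\infty(\RR)$,
\begin{equation}\label{eq-comb}
h^{-\frac12}\int\psi(t)\kappa_h(t)\,\mathrm{d}t\to\sum_{t_0\in\mathcal{T}}c(t_0)\psi(t_0),\qquad c(t_0):=\int_\RR\langle e^{is\ell^w}\phi,\cM_{t_0}\phi\rangle\,\mathrm{d}s.
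\end{equation}
Note that $c(0)=\int e^{-s^2|\ell|^2/4}\mathrm{d}s>0$.

For real $\theta\in C^\infty_c(\RR)$ set
\[
w_h(\theta):=h^{-\frac14}\int\theta(t)e^{i\lambda t}U(t)\phi_h\,\mathrm{d}t.
\]
Then $(P-\lambda)w_h(\theta)=-iw_h(\theta')$, and \eqref{eq-comb} gives
\begin{equation}\label{eq-norm}
\|w_h(\theta)\|^2\to\sum_{t_0\in\mathcal{T}}c(t_0)e^{i\lambda t_0}\int\theta(t)\theta(t+t_0)\,\mathrm{d}t.
\end{equation}
The family $w_h(\theta)$ is therefore bounded. By Lemma~\ref{lem-packets}(b), its scalar product with any smooth function is $O(h^\infty)$, so it tends weakly to $0$.

If $\supp\theta\subset(0,T(\rho))$, only $t_0=0$ contributes to \eqref{eq-norm}. Then \eqref{eq-weyl} bounds $\dist(\lambda,\sigma_\ess(P))$ by $\|\theta'\|/\|\theta\|$, and the infimum of this ratio is $\pi/T(\rho)$.

Now let $\gamma$ be neutral, $T=T(\rho)$, $\epsilon=(-1)^{\nu(\gamma)/2}$ and $\lambda\in\sigma_\gamma$, so that $\epsilon e^{i\lambda T}=1$. For $k\in\ZZ$ we have $\cM_{kT}=\cM_T^k$. By Lemma~\ref{lem-packets}(c) and \eqref{eq-shear}, $\cM_{kT}\phi=\epsilon^k\phi+\ell^wg$ with some $g\in\cS$. The term $\ell^wg$ contributes to $c(kT)$ the integral of the derivative of a Schwartz function of $s$, which is zero. Hence $c(kT)=\epsilon^kc(0)$, and the limit in \eqref{eq-norm} equals
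\[
c(0)\int_0^T\Big(\sum_{k\in\ZZ}\theta(t+kT)\Big)^2\mathrm{d}t.
\]
Choose $\theta$ with $\sum_k\theta(\cdot+kT)=1$. The limit is then positive for $\theta$ and zero for $\theta'$, so $\lambda\in\sigma_\ess(P)$.
\end{proof}

For the opposite inclusion we extract a limit profile from an arbitrary singular sequence. The main point is to choose well the place in phase space at which the limit is taken.

\begin{lemma}\label{lem-limit}
Let $\lambda\in\sigma_\ess(P)$ and $T_0\ge0$. There exist a chart, points $\rho_j\to\rho_*\in T^*V\setminus0$, numbers $h_j\to0$, functions $u_j\in L^2(\Sigma)$ with $\|u_j\|\le Ch_j^{-(d+1)/2}$ and a non-zero $v\in\cS'$ with the following property. If $I_j:=I_{\rho_j,h_j}$, $f_j\to f$ in $\cS$ and $t_j\in[0,T_0]$, then
\begin{align}
\langle I_jf_j,u_j\rangle&\to\langle f,v\rangle,\label{eq-l1}\\
\langle(P-\lambda)I_jf_j,u_j\rangle&\to0,\label{eq-l2}\\
\big\langle\big(e^{i\lambda t_j}U(t_j)-1\big)I_jf_j,u_j\big\rangle&\to0.\label{eq-l3}
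\end{align}
The points $\rho_j$ may be replaced by $\rho_j+\sqrt{h_j}X_j$ for any convergent sequence $X_j\in\RR^{2d}$, after a suitable change of $u_j$ and $v$.
\end{lemma}

\begin{proof}
Take a normalized sequence $w_j\in\dom P$ converging weakly to $0$ such that $r_j:=(P-\lambda)w_j$ satisfies $\|r_j\|<\varepsilon_j\to0$. Passing to a subsequence, we find a chart and a real $\chi_0\in C_c^\infty(V)$ with $\|\chi_0w_j\|\ge c>0$.

For $x\in\RR^d$ and $|\eta|\ge1$, write $K_{x,\eta}$ and $I_{x,\eta}$ for the operators with $\rho=(x,\eta/|\eta|)$ and $h=1/|\eta|$. Double integrals below are taken over all such $(x,\eta)$ unless stated otherwise. Plancherel's theorem in $x$ gives, for $u\in L^2(\RR^d)$ and $f\in\cS$,
\begin{gather*}
\iint|\langle K_{x,\eta}f,u\rangle|^2\,\mathrm{d}x\,\mathrm{d}\eta=(2\pi)^d\int m_f(\zeta)|\hat u(\zeta)|^2\,\mathrm{d}\zeta,\\
m_f(\zeta):=\int_{|\eta|\ge1}\Big|\hat f\Big(\frac{\zeta-\eta}{|\eta|^{1/2}}\Big)\Big|^2\frac{\mathrm{d}\eta}{|\eta|^{d/2}}.
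\end{gather*}
Treating separately the region $|\zeta-\eta|\le|\eta|/2$ and its complement, we see that $m_f$ is bounded by $C\sup_\zeta(1+|\zeta|)^{2d+2}|\hat f(\zeta)|^2$. For the Hermite functions $\phi_\alpha$ this bound grows polynomially in $|\alpha|$. So for a large $N_1$, the Hilbert norm $\|v\|_-^2:=\sum_\alpha(1+|\alpha|)^{-N_1}|\langle\phi_\alpha,v\rangle|^2$ satisfies
\[
\iint\|I_{x,\eta}^*u\|_-^2\,\mathrm{d}x\,\mathrm{d}\eta\le C\|u\|^2,\qquad u\in L^2(\Sigma).
\]
Consequently the positive functions
\begin{multline*}
F_j(x,\eta):=\|I^*_{x,\eta}w_j\|_-^2+\varepsilon_j^{-2}\|I^*_{x,\eta}r_j\|_-^2\\
+\varepsilon_j^{-2}\int_0^{T_0}\|I^*_{x,\eta}U(-s)r_j\|_-^2\,\mathrm{d}s+(1+|x|)^{-d-1}|\eta|^{-d-1}
\end{multline*}
satisfy $\iint F_j\le C$.

Put $\omega_j(x,\eta):=\langle K_{x,\eta}\phi,\chi_0w_j\rangle$. The function $m_\phi$ is continuous and positive, and the region $|\eta-\zeta|\le|\zeta|^{1/2}$ bounds it from below for large $\zeta$. Thus $\inf m_\phi>0$ and $\iint|\omega_j|^2\ge c'>0$. For fixed $R$, the contribution of $|\eta|\le R$ tends to $0$, since the Fourier transforms of $\chi_0w_j$ are uniformly bounded and tend to $0$ pointwise. Hence there are $R_j\to\infty$ such that $\iint_{|\eta|\ge R_j}|\omega_j|^2\ge c'/2$ for large $j$. Comparing with the bound for $F_j$, we find points $(x_j,\eta_j)$ with
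\begin{equation}\label{eq-select}
|\eta_j|\ge R_j,\qquad F_j(x_j,\eta_j)\le C|\omega_j(x_j,\eta_j)|^2.
\end{equation}

Set $h_j:=1/|\eta_j|$, $\rho_j:=(x_j,h_j\eta_j)$, $u_j:=w_j/\omega_j(x_j,\eta_j)$ and $v_j:=I_j^*u_j$. Then $\|v_j\|_-\le C$ and
\[
\big\langle\chi_0(x_j+\sqrt{h_j}\,\cdot)\phi,v_j\big\rangle=1.
\]
This forces $\dist(x_j,\supp\chi_0)\to0$, since otherwise the first argument would tend to $0$ in $\cS$ along a subsequence. We may therefore assume that $\rho_j\to\rho_*=(x_*,\xi_*)$ with $x_*\in V$, and that $v_j$ converges weakly to some $v$ for the norm $\|\cdot\|_-$. This gives \eqref{eq-l1}, and $v\ne0$ because $\chi_0(x_*)\langle\phi,v\rangle=1$. By \eqref{eq-select}, the last term of $F_j$ gives the bound for $\|u_j\|$ and the second term gives \eqref{eq-l2}. The third term gives \eqref{eq-l3}, whose left-hand side is bounded in modulus by $\int_0^{T_0}|\langle f_j,I_j^*U(-s)(P-\lambda)u_j\rangle|\,\mathrm{d}s$.

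Finally, $I_{\rho_j+\sqrt{h_j}X_j,h_j}$ is equal to $I_j$ composed with the phase space translation by $X_j$, up to a constant of modulus one. These translations converge on $\cS$, and the constant can be absorbed into $u_j$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm1}]
Part (a) follows from Lemma~\ref{lem-orbit}. Assume $T_*<\infty$. Lemma~\ref{lem-periods}(b) gives the density of the neutral orbits, and Lemmas~\ref{lem-crit} and~\ref{lem-orbit} give the inclusion $\supseteq$. Let $\lambda\in\sigma_\ess(P)$ and apply Lemma~\ref{lem-limit} with $T_0=T_*$. As $\|u_j\|$ grows polynomially, the remainders $O(h^N)$ in Lemma~\ref{lem-packets} are negligible in \eqref{eq-l2} and \eqref{eq-l3} when $N$ is large. Put
\[
b_j:=b_{\rho_j,h_j},\qquad\beta_j:=h_j^{-1}|p(\rho_j)|+h_j^{-1/2}|\mathrm{d}p(\rho_j)|.
\]
We pass to subsequences without further comment.

\emph{Case 1: $\beta_j$ is bounded.} Then $\rho_*\in Z_0$ and $b_j\to b=c+\ell+q_{\rho_*}$, with $c\in\RR$ and a linear form $\ell$. The functions $h_j^{-1}p(\rho_j+\sqrt{h_j}X)$ converge to $b$ in $C^1$ on compact sets.

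Suppose that $b$ has a critical point $X$. After replacing $\rho_j$ by $\rho_j+\sqrt{h_j}X$ we have $\ell=0$. Then $p(\rho_j)/h_j\to c$ and $|\mathrm{d}p(\rho_j)|^2/h_j\to0$, so $c\in J_{\rho_*}$. Lemma~\ref{lem-packets}(a), \eqref{eq-l1} and \eqref{eq-l2} give $(q^w_{\rho_*}+c-\lambda)v=0$, and $\lambda\in\sigma_{\rho_*}$ by Lemma~\ref{lem-quad}.

Suppose that $b$ has no critical point. Then there is a vector $e$ in the kernel of the Hessian $\mathrm{d}^2p(\rho_*)$ with $\ell(e)=1$, so that $b(se)=c+s$ and $\mathrm{d}b(se)=\ell$. For $s\ne-c$, the quotient $|\mathrm{d}p|^2/p$ at the points $\rho_j+\sqrt{h_j}\,se$ tends to $|\ell|^2/(c+s)$. Letting $s\to\pm\infty$ and taking diagonal sequences, we get $J_{\rho_*}=\RR$. Again $\lambda\in\sigma_{\rho_*}$.

\emph{Case 2: $\beta_j\to\infty$.} Now $b_j/\beta_j\to c+\ell$ with $|c|+|\ell|=1$. Dividing \eqref{eq-l2} by $\beta_j$ and using Lemma~\ref{lem-packets}(a) and \eqref{eq-l1}, we obtain $(c+\ell^w)v=0$. As $v\ne0$, we have $\ell\ne0$. The functions $(\beta_jh_j)^{-1}p(\rho_j+\sqrt{h_j}X)$ converge to $c+\ell$ in $C^1$ on compact sets. So there is a convergent sequence $X_j$ with $\rho_j+\sqrt{h_j}X_j\in Z_1$, and by Lemma~\ref{lem-periods}(b) we can choose these points on neutral orbits $\gamma_j$. We take them as the new $\rho_j$, repeat the passage to the limit and normalize $\ell$. This gives
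\[
\ell_j:=\frac{\mathrm{d}p(\rho_j)}{|\mathrm{d}p(\rho_j)|}\to\ell,\qquad\ell^wv=0.
\]

Let $T_j:=T(\rho_j)\le T_*$ and $\epsilon_j:=(-1)^{\nu(\gamma_j)/2}$. The matrices $\mathrm{d}\Phi_{T_j}(\rho_j)=1+H_{\ell_j\ell_j'}$ are bounded, so we may assume that $\ell_j'\to\ell'$, with $\{\ell,\ell'\}=0$. We may also assume that $\epsilon_je^{i\lambda T_j}\to\zeta$. By Lemma~\ref{lem-packets}(b,c), \eqref{eq-l1} and \eqref{eq-l3} with $t_j=T_j$,
\[
\big\langle\zeta e^{-i(\ell\ell')^w}f-f,v\big\rangle=0,\qquad f\in\cS.
\]
By \eqref{eq-shear} and $\ell^wv=0$ this reduces to $\langle(\zeta-1)f,v\rangle=0$, whence $\zeta=1$. The periods $T_j$ are bounded away from $0$ by Lemma~\ref{lem-periods}(a), so $\dist(\lambda,\sigma_{\gamma_j})\to0$. This proves the inclusion $\subseteq$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm2}]
The sums in (d) are the eigenvalues of $\tr W-W$. For each component $\Sigma'$ of $\Sigma$ the set $T^*\Sigma'\setminus0$ is connected, because $d\ge2$. Hence (d) means that $Z=\emptyset$.

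The implication (d)$\Rightarrow$(c) is obtained as in \cite{CPP}. The operator $P$ is elliptic, so $\dom P=H^1(\Sigma)$. By \eqref{eq-krein}, any $u\in\dom\cL$ has the form $u_0+G_z\varphi$ with $u_0\in\dom A$ and $\Lambda^{1/2}\varphi\in H^{1/2}(\Sigma)$, and therefore $u\in H_0^1(\Omega)$. Clearly (c) implies (b), and (b) implies (a) by Rellich's theorem. To close the circle we show that $\sigma_\ess(\cL)$ is unbounded if $Z\ne\emptyset$.

We begin with an observation. Suppose that $\rho\in Z_0$, that $q_\rho=0$, and that $p$ is not identically zero in any neighbourhood of $\rho$. Then $J_\rho$ contains a half-line. To see this, assume for instance that $p$ takes positive values arbitrarily close to $\rho$, and use coordinates centred at $\rho$. Given $\delta>0$, choose $r\in(0,\delta)$ such that $|p(X)|\le\delta|X|^2/8$ for $|X|\le r$, and choose $X_0$ with $|X_0|<r/2$ and $p(X_0)>0$. The function $p(X)-\delta|X-X_0|^2$ is positive at $X_0$ and negative for $|X|=r$. So it has a positive interior maximum on the ball, at a point $X_1$. There $p(X_1)>0$ and
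\[
|\mathrm{d}p(X_1)|^2=4\delta^2|X_1-X_0|^2\le4\delta\,p(X_1).
\]
Letting $\delta\to0$ we obtain $[0,\infty)\subseteq J_\rho$.

If $Z_1\ne\emptyset$, then $\sigma_\ess(\cL)$ contains an infinite arithmetic progression by Theorem~\ref{thm1}. Let $Z=Z_0\ne\emptyset$. Each component $\Sigma'$ has a point at which $W$ is definite, for example a point farthest from the origin, and there $p\ne0$. By connectedness, $Z$ has a boundary point $\rho$. If $q_\rho\ne0$, the operator $q^w_\rho$ is unbounded. If $q_\rho=0$, the observation applies. In both cases the set $\sigma_\rho\subseteq\sigma_\ess(\cL)$ is unbounded.

Finally, if an open part of $\Sigma$ lies in a hyperplane, then $Z$ has non-empty interior. We apply the observation and Lemma~\ref{lem-crit} at a boundary point of this interior.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm3}]
For $k\in\mathbb{N}$ let $\mathcal{O}_k$ be the set of embeddings for which $Z=\emptyset$ or $T_*>k$. By Theorem~\ref{thm1} it suffices to show that each $\mathcal{O}_k$ is open and dense. A point of $Z_1$ persists under small perturbations, and by Lemma~\ref{lem-periods}(a) its period is lower semicontinuous. So $\mathcal{O}_k$ is open.

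Suppose that a non-empty open set $\mathcal{U}\subset\mathcal{E}$ does not meet $\mathcal{O}_k$. For an embedding in $\mathcal{U}$, the map $\tr W-W$ fails to be definite at some point $x_0$. The correspondence $W\mapsto\tr W-W$ is a linear isomorphism of the symmetric $d\times d$ matrices, and $W_{x_0}$ can be perturbed in any direction. We may thus fix an embedding in $\mathcal{U}$ for which $\tr W-W$ is invertible and indefinite at $x_0$. Pick $\rho\in Z$ over $x_0$. Then $\partial_\xi p(\rho)\ne0$, so $\rho\in Z_1$, and its orbit projects to a non-constant closed curve $\Gamma\subset\Sigma$.

Given a real $f\in C^\infty(\Sigma)$, consider the embeddings $x+sf(x)N_-(x)$, their symbols $p_s$ and flows $\Phi_t^s$, and put $\dot p:=\partial_sp_s|_{s=0}$. We claim that
\begin{equation}\label{eq-avg}
\int_0^{T(\rho)}\dot p(\Phi_t\rho)\,\mathrm{d}t=0.
\end{equation}
Choose a smooth curve $\rho_s$ with $\rho_0=\rho$ and $p_s(\rho_s)=0$, and write $F(s,t)=(x,\xi):=\Phi^s_t\rho_s$. Since $\xi\cdot\partial_tx=p_s(F)=0$, Hamilton's equations give
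\begin{equation}\label{eq-var}
\partial_t(\xi\cdot\partial_sx)=\partial_t\xi\cdot\partial_sx-\partial_s\xi\cdot\partial_tx=-\mathrm{d}p_s(\partial_sF)=(\partial_sp_s)(F).
\end{equation}
For small $s$ the orbit of $\rho_s$ is closed, with period at most $k$. Along some sequence $0\ne s_j\to0$ these periods $T_j$ converge to a positive multiple $\tau$ of $T(\rho)$. In a chart at $\rho$,
\begin{align*}
0&=F(s_j,T_j)-F(s_j,0)\\
&=s_j\big(\partial_sF(0,\tau)-\partial_sF(0,0)\big)+(T_j-\tau)H_p(\rho)+O\big(s_j^2+(T_j-\tau)^2\big).
\end{align*}
Hence $T_j-\tau=O(s_j)$, and $\partial_sF(0,\tau)-\partial_sF(0,0)$ is a multiple of $H_p(\rho)$. The form $\xi\cdot\mathrm{d}x$ vanishes on $H_p(\rho)$. Integrating \eqref{eq-var} over $[0,\tau]$ at $s=0$ gives \eqref{eq-avg}.

It remains to find an $f$ that violates \eqref{eq-avg}. If $n=3$, take $f=1$. In a principal frame,
\[
p_s=-\frac{k_2(1+sk_2)\xi_1^2+k_1(1+sk_1)\xi_2^2}{(1+sk_1)^2(1+sk_2)^2\,|\xi|_s}.
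\]
On $Z$ we have $k_2\xi_1^2+k_1\xi_2^2=0$, so that $\dot p=k_1k_2|\xi|\le0$, with strict inequality at $\rho$. This contradicts \eqref{eq-avg}.

Let $n\ge4$. The critical values of the parametrization of $\Gamma$ form a compact set of zero length. Among the other points of $\Gamma$, choose one with the least number of preimages. Near it $\Gamma$ is a finite union of embedded arcs, and by minimality these arcs coincide. Take coordinates $y$ in which the arc is $\{y_2=\dots=y_d=0\}$, and let $f$ be $y_2^2+\dots+y_d^2$ times a non-negative cut-off equal to $1$ near the chosen point. Then $f$ and $\mathrm{d}f$ vanish on $\Gamma$. So on $\Gamma$ the metric is stationary in $s$ and $\partial_sW=-\Hess f$, which gives
\[
\dot p=\frac{(\tr\Hess f)|\xi|^2-\Hess f(\xi,\xi)}{|\xi|}.
\]
On $\Gamma$ the Hessian of $f$ is non-negative, and at the chosen point it has rank $d-1\ge2$. Thus $\dot p\ge0$ along the orbit and $\dot p>0$ somewhere on it, again contradicting \eqref{eq-avg}.
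\end{proof}

\begin{remark}
Let $n=3$, and let an open part of $\Sigma$ be a cylinder over a plane curve with curvature $k(s)$. If $(\sigma,\zeta)$ are dual to the arclength $s$ and the axial coordinate, then $p=-k(s)\zeta^2/|\xi|$. The points with $\zeta=0$ lie in $Z_0$, and there $q_\rho=-k(s)\zeta^2/|\sigma|$. Lemma~\ref{lem-crit} gives $(-\infty,0]\subseteq\sigma_\ess(\cL)$ if $k>0$ somewhere, and $[0,\infty)\subseteq\sigma_\ess(\cL)$ if $k<0$ somewhere. For circular cylinders these are the spectral inclusions of \cite{P26}, which are obtained there with explicit quasimodes.
\end{remark}

\section{Proof of Proposition~\ref{prop4}}\label{sec5}

In (a) and (b) there are no points of $Z$ over the poles. Elsewhere we use the height $z$ and the polar angle $\vartheta$, with dual variables $\zeta$ and $\eta$. The principal curvatures are $-r''/w^3$ and $1/(rw)$, so that
\[
p=-\frac{\zeta^2-\mathcal{V}(z)\eta^2}{rw^3|\xi|},\qquad\mathcal{V}:=\frac{r''}{r},\qquad|\xi|^2=\frac{\zeta^2}{w^2}+\frac{\eta^2}{r^2}.
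\]
In particular, $\eta\ne0$ on $Z$.

(a) Here $r=\sqrt{1-z^4}$. Thus $\mathcal{V}<0$ for $z\ne0$, and $\mathcal{V}=-6z^2+O(z^6)$. Hence $Z=Z_0=\{z=\zeta=0\}$. Near any $\rho\in Z$ one has $|\mathrm{d}p|^2\ge c(z^2+\zeta^2)\ge c'|p|$, so $J_\rho=\{0\}$. If $\eta_0$ is the value of $\eta$ at $\rho$, then $q_\rho=-(\zeta^2+6\eta_0^2z^2)/|\eta_0|$. The spectrum of $q_\rho^w$ consists of the numbers $-\sqrt6\,(2j+1)$, $j\ge0$, and Theorem~\ref{thm1}(b) applies.

(b) The function $\mathcal{V}$ is positive exactly on $(z_-,z_+)$ and has simple zeros, so $Z_0=\emptyset$. For each value of the conserved quantity $\eta$, the point $(z,\zeta)$ runs through the simple closed curve $\zeta^2=\mathcal{V}(z)\eta^2$. On $Z$ we have
\[
\dot z=-\frac{2\zeta}{rw^3|\xi|},\qquad\dot\vartheta=\frac{2\mathcal{V}\eta}{rw^3|\xi|},\qquad|\xi|=\frac{|\eta|\sqrt{w^2+rr''}}{rw}.
\]
One turn therefore takes the time $\tau$ and changes $\vartheta$ by $\pm\alpha$. If $\alpha/2\pi$ is irrational, no orbit in $Z$ is closed and Theorem~\ref{thm1}(a) applies. Otherwise all these orbits have least period $l\tau$ and are neutral. To compute the Maslov index, take for $\Pi$ the tangent plane to the invariant Lagrangian torus $\{p=0,\ \eta=\mathrm{const}\}$. This torus is the product of the above curve and a circle $\eta=\mathrm{const}$, so each turn contributes $\pm2$, and $\nu=\pm2l$. Theorem~\ref{thm1}(b) gives the stated formula.

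Under a perturbation $\delta r\in C_c^\infty(z_-,z_+)$, the first variation of $\alpha$ is $\int(y''-\mathcal{V}y)\,\delta r\,\mathrm{d}z$ with $y=(rr'')^{-1/2}$. As $y$ is unbounded on $(z_-,z_+)$, it does not solve $y''=\mathcal{V}y$. So $\alpha$ fills an interval as $r$ varies, and both cases occur.

(c) Let $s$ be the arclength along the meridians, $\zeta$ its dual variable, and $k(s)$ the principal curvature in the direction of the parallels. Then $p=-k(s)|\zeta|+O(\eta^2)$. On the top circle of the torus $k=0$ and $k'\ne0$. Over this circle, the points with $\eta=0$ lie in $Z_1$ and move according to $\dot s=\dot\vartheta=\dot\eta=0$ and $\dot\zeta=k'|\zeta|$. Their orbits are not closed, and Theorem~\ref{thm1}(a) applies. \qed

\appendix

\section{Proof of Lemma~\ref{lem-quad}}\label{app}

Assume first that all eigenvalues of $H_q$ are purely imaginary. Then $\exp tH_q$ grows polynomially in $t$. By \eqref{eq-egorov}, so does every Schwartz seminorm of $e^{itq^w}f$ for $f\in\cS$. For real $g\in C_c^\infty(\RR)$, the integral $g(q^w)f=(2\pi)^{-1/2}\int\hat g(t)e^{itq^w}f\,\mathrm{d}t$ thus converges in $\cS$, and
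\[
\langle g(q^w)f,v\rangle=g(\lambda)\langle f,v\rangle.
\]
If $\lambda\notin\sigma(q^w)$, we can choose $g$ with $g(\lambda)=1$ and $g(q^w)=0$. This gives $v=0$, a contradiction.

Otherwise there is a non-zero complex linear form $\ell$ with $\ell\circ\exp tH_q=e^{\beta t}\ell$ and $a:=2\operatorname{Re}\beta\ne0$. The constant $\{\ell,\bar\ell\}$ is preserved by the flow and is also multiplied by $e^{at}$, so it vanishes. In suitable linear symplectic coordinates, $|\ell|^2$ is therefore $Y_1^2$ or $Y_1^2+Y_2^2$. Hence $B:=(|\ell|^2)^w$ is self-adjoint, non-negative and injective, and $e^{itq^w}Be^{-itq^w}=e^{at}B$ by \eqref{eq-egorov}. It follows that $B^{-is}q^wB^{is}=q^w+as$ for all $s\in\RR$. The spectrum of $q^w$ is thus invariant under translations, and $\sigma(q^w)=\RR$. \qed

\end{document}
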